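\documentclass[twoside,11pt]{amsart}
\usepackage{amsmath}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\def\Z{{\mathbb Z}}
\def\F{{\mathbb F}}
\def\Aut{{\rm Aut}}
\def\id{{\rm id}}

\begin{document}

\title[$G$-Toeplitz arrays and automorphisms of subshifts]{$G$-Toeplitz arrays and groups which embed in the automorphism group of no subshift.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass{Primary: 37B10; Secondary: 37B05, 20E26, 20F10}
\keywords{Automorphism group, subshift, expansive action, Toeplitz array, residually finite group}

\begin{abstract}
We show that not every countable group is a group of automorphisms of a subshift. Starting from a $G$-Toeplitz
array, we build a finitely generated, residually finite, solvable group which embeds in the automorphism group
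of no subshift, whatever its entropy, over $\Z$, over $\Z^d$, or over any group of subexponential growth. The
same holds for all the expansive actions of these groups. We deduce that there are infinite finitely presented
groups, and infinite simple amenable groups, which act by automorphisms on such systems only trivially.
\end{abstract}

\maketitle

\section{Introduction}

By a classical theorem of Curtis, Hedlund and Lyndon (see \cite{He}), the automorphisms of a subshift are given
by local rules, and so they form a countable group. This leads to a basic question: is countability the only
restriction on the subgroups, that is, does every countable group embed in the automorphism group of some
subshift? The purpose of this work is to answer this question in the negative.

Restrictions are known for special classes of subshifts. Boyle, Lind and Rudolph prove in \cite{BLR} that the
automorphism group of a mixing shift of finite type is residually finite, and that its finitely generated
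subgroups have a solvable word problem. Salo obtains finer obstructions for full shifts in \cite{Sa1}, and he
deduces that their automorphism groups in high dimension do not embed in those of low dimension. General
subshifts escape these constraints: their automorphism groups may contain $\mathbb Q$ \cite{BLR} or any
countable locally finite group \cite{PS} (see also \cite{Sa2}). The work closest to ours is that of Cyr, Franks,
Kra and Petite \cite{CFKP}. They give the first countable groups which embed in the automorphism group of no
subshift \emph{of zero entropy}, namely those with an exponentially distorted element. As far as we know, no
countable group had been excluded without a hypothesis on the subshift. If expansiveness is dropped there is no
restriction at all, since every countable group embeds in the centralizer of a minimal Cantor system
(\cite{CP2}, \cite{GTWZ}).

Our examples come from the construction of $G$-Toeplitz arrays given by Cortez and Petite in \cite{CP1} for a
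residually finite group $G$. Such an array is filled in stages, along the cosets of a decreasing sequence of
subgroups of finite index. Each stage is periodic, and yet it can be prescribed freely on a fixed proportion of
an arbitrarily large ball. We write the array in the commutators of a central extension $W$ of a wreath
product, in the manner of P.~Hall \cite{Ha}, with one central generator for each stage. The periodicity makes
$W$ residually finite. The freedom allows us to put more information in the short relations of $W$ than a
window of one point of a subshift can hold. We prove in this way that $W$ is a group of automorphisms of a
$G$-subshift, but of no expansive action of a group which grows more slowly than $G$. For $G=\Z^2$ this gives a
residually finite solvable group which embeds in the automorphism group of no one-dimensional subshift.

The plan is the following. Section 2 contains the definitions. In Section 3 we show that a finitely generated
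group of automorphisms of an expansive system is simulated by finite networks of controlled size, and we count
these networks, as Shannon did for circuits in \cite{Sh}. In Section 4 we define and study the group associated
to a Toeplitz array. In Section 5 we construct an array which defeats all the small networks, and we deduce the
main result (Theorem \ref{main}), together with finitely presented and simple amenable examples. Lastly, in
Section 6, we show that a hypothesis on the growth is needed: over a group which is not supramenable, every
countable group is a group of automorphisms of a subshift. For the finitely generated linear or elementary
amenable groups, this gives a complete dichotomy.

\section{Basic definitions and background}

The neutral element of any group is written $e$, and $\F_2$ is the field with two elements.

\subsection{Expansive systems and their automorphisms}
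A {\em system} $(X,H)$ is an action $(h,x)\mapsto h.x$ of a countable group $H$ by homeomorphisms of a nonempty
compact metric space $(X,d)$. Its {\em automorphism group} $\Aut(X,H)$ consists of the homeomorphisms of $X$
which commute with the action. The system is {\em expansive} if there is $\delta>0$, called an {\em expansivity
constant}, such that $d(h.x,h.y)\leq\delta$ for all $h\in H$ implies $x=y$.

For a finite alphabet $\Sigma$, the group $H$ acts on $\Sigma^H$ by $(g.u)(h)=u(hg)$. An {\em $H$-subshift} is
a nonempty closed invariant subset of $\Sigma^H$. Every subshift is expansive. A {\em block map} is a map
$\phi:\Sigma^H\to\Sigma^H$ of the form
$$\phi(u)(h)=\Phi\big((u(kh))_{k\in K}\big),$$
where $K\subseteq H$ is finite and $\Phi:\Sigma^K\to\Sigma$. It is continuous and it commutes with the action.
We will produce automorphisms by means of the next lemma.

\begin{lemma}\label{realization}
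Let $Q$ be a group with a symmetric generating set $S$, acting on the right on a nonempty set $Y$. Let
$\theta:Y\to\Sigma^H$ be a map such that:
\begin{enumerate}
\item for each $s\in S$ there is a block map $\phi_s$ with $\phi_s(\theta(y))=\theta(ys)$ for all $y\in Y$;
\item if $\omega\in Q$ satisfies $\theta(y\omega)=\theta(y)$ for all $y\in Y$, then $\omega=e$.
\end{enumerate}
Then $Q$ embeds in the automorphism group of an $H$-subshift.
\end{lemma}

\begin{proof}
Let $X$ be the closure of $X_0=\{h.\theta(y):h\in H,\ y\in Y\}$. Each $\phi_s$ maps $X_0$ into itself, hence $X$
into itself. If $\omega=s_1\cdots s_m$, the map $\phi_{s_m}\circ\cdots\circ\phi_{s_1}$ sends $h.\theta(y)$ to
$h.\theta(y\omega)$. By density, its restriction $\phi_\omega$ to $X$ depends only on $\omega$. We have
$\phi_e=\id$ and $\phi_{\omega\omega'}=\phi_{\omega'}\circ\phi_\omega$. So $\omega\mapsto\phi_{\omega^{-1}}$ is
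a homomorphism from $Q$ to $\Aut(X,H)$, and it is injective by (2).
\end{proof}

\subsection{Growth}
Throughout the paper, $G$ is an infinite, finitely generated, residually finite group, and $T$ is a finite
symmetric generating set of $G$. We write $B_n$ for the ball of radius $n$ centered at $e$ in the word metric,
and $\gamma(n)=|B_n|$.

\begin{definition}
A countable group $H$ {\em grows more slowly than $G$} if for every finite set $K\subseteq H$ there is
$\alpha<1$ such that $|K^n|\leq\gamma(n)^\alpha$ for all large $n$.
\end{definition}

For instance, $\Z^d$ grows more slowly than $\Z^{d+1}$. We say that a countable group has {\em subexponential
growth} if all its finitely generated subgroups do. Such a group grows more slowly than any $G$ of exponential
growth.

\subsection{$G$-Toeplitz arrays}
An element $x\in\{0,1\}^G$ is a {\em $G$-Toeplitz array} if for each $g\in G$ there is a subgroup $\Gamma$ of
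finite index such that $x$ is constant on $g\Gamma$. As in \cite[Section 6]{CP1}, we obtain such arrays by
filling cosets in successive stages.

\begin{definition}\label{adapted}
A {\em scheme} is a sequence $(\Gamma_k,v_k)_{k\geq0}$, with $\Gamma_0=G$ and $v_0=e$, such that:
\begin{itemize}
\item the $\Gamma_k$ are decreasing normal subgroups of finite index in $G$, and $\bigcap_k\Gamma_k=\{e\}$;
\item the cosets $v_k\Gamma_k$ are decreasing, and $\bigcap_kv_k\Gamma_k=\emptyset$.
\end{itemize}
Its {\em stages} are the sets $J_k=v_{k-1}\Gamma_{k-1}\setminus v_k\Gamma_k$, for $k\geq1$. An array
$x\in\{0,1\}^G$ is {\em adapted} to the scheme if, for every $k\geq1$, it is constant on each coset of $\Gamma_k$
contained in $J_k$ and it takes the value $1$ somewhere in $J_k$.
\end{definition}

The stages form a partition of $G$, and $J_k$ is a union of cosets of $\Gamma_k$. So an adapted array is a
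$G$-Toeplitz array.

\section{Simulation of automorphisms by finite networks}

Let $S$ be a finite set of letters, and let $q\geq2$ and $N\geq1$ be integers.

\begin{definition}
Let $A=\{1,\ldots,q\}$ and $I=\{1,\ldots,N\}$. The elements of $A$ are called {\em symbols}, and those of $I$
{\em cells}. A {\em $(q,N)$-network over $S$} consists of:
\begin{itemize}
\item for each $s\in S$, a map $F_s:A^I\to A^I$, each coordinate of which depends on at most $q$ coordinates of
the argument;
\item an initial state $u\in A^I$ and a set $A_1\subseteq A$.
\end{itemize}
For a word $w=s_1\cdots s_m$ we set $F_w=F_{s_1}\circ\cdots\circ F_{s_m}$. The network {\em accepts} $w$ if
$F_w(u)(1)\in A_1$, and it {\em rejects} $w$ otherwise.
\end{definition}

If $q\leq q'$ and $N\leq N'$, a $(q,N)$-network can be turned into a $(q',N')$-network which accepts the same
words, by adding unused symbols and cells. We denote by $M(q,N)$ the number of $(q,N)$-networks over $S$.

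\begin{lemma}\label{count}
There is a constant $c$, depending only on $q$ and $|S|$, such that $\log_2M(q,N)\leq cN\log_2(2N)$ for every
$N\geq1$.
\end{lemma}

\begin{proof}
A coordinate of a map $F_s$ is determined by a list of $q$ cells and a function $A^q\to A$. Therefore
$$M(q,N)\leq\big(N^q\,q^{q^q}\big)^{|S|N}\,q^N\,2^q,$$
and it suffices to take logarithms.
\end{proof}

The next proposition is the source of the obstruction. The whole system may contain an arbitrary amount of
information. But a single point suffices to distinguish a given automorphism from the identity, and the words of
length $n$ only read a window of this point whose radius is proportional to $n$.

\begin{proposition}\label{simulation}
Let $(X,H)$ be an expansive system, let $Q$ be a group with a finite symmetric generating set $S$, and let
$\rho:Q\to\Aut(X,H)$ be a homomorphism. There exist $q\geq2$ and a finite set $K\subseteq H$ containing $e$ with
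the following property. For every $z\in Q$ such that $\rho(z)\neq\id$ and every $n\geq1$, there is a
$(q,|K^n|)$-network over $S$ which
\begin{enumerate}
\item accepts all the words of length at most $n$ that represent $z$;
\item rejects all the words of length at most $n$ that represent $e$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $2\varepsilon$ be an expansivity constant, and let $A\subseteq X$ be a finite set such that every point of
$X$ is at distance at most $\varepsilon/2$ from $A$.

\medskip

{\it \underline{Step 1:} local rules.} There is a finite set $K\subseteq H$ containing $e$ such that, for all
$x,y\in X$ and $s\in S$,
\begin{equation}\label{window}
d(k.x,k.y)\leq2\varepsilon\ \mbox{ for all }k\in K\quad\Longrightarrow\quad
d(\rho(s)x,\rho(s)y)\leq\varepsilon/2.
\end{equation}
Otherwise, we take a counterexample for each term of an increasing sequence of finite sets which exhausts $H$.
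Along a subsequence, $s$ is constant and the two points converge to some $x$ and $y$. Then
$d(h.x,h.y)\leq2\varepsilon$ for all $h\in H$, so $x=y$, while $d(\rho(s)x,\rho(s)y)\geq\varepsilon/2$. This is
absurd.

For $s\in S$ we define $f_s:A^K\to A$ as follows. Given $p\in A^K$, suppose that some $y\in X$ satisfies
$d(k.y,p(k))\leq\varepsilon$ for all $k\in K$. We choose one such $y$, and we take for $f_s(p)$ a point of $A$ at
distance at most $\varepsilon/2$ from $\rho(s)y$. If there is no such $y$, the value $f_s(p)$ is arbitrary. By
(\ref{window}), for every $x\in X$ and $p\in A^K$,
\begin{equation}\label{rule}
d(k.x,p(k))\leq\varepsilon\ \mbox{ for all }k\in K\quad\Longrightarrow\quad d(\rho(s)x,f_s(p))\leq\varepsilon.
\end{equation}
We set $q=\max\{2,|A|,|K|\}$. Neither $q$ nor $K$ depends on $z$ or $n$.

\medskip

{\it \underline{Step 2:} the maps $F_s$.} The symbols of the network are the points of $A$, together with unused
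symbols if $|A|<q$. Its cells are the elements of $K^n$, the first cell being $e$. With the convention
$K^0=\{e\}$, we put
$$F_s(u)(h)=f_s\big((u(kh))_{k\in K}\big)\quad\mbox{if }h\in K^{n-1},$$
and $F_s(u)(h)=u(h)$ for the other cells.

Let us say that $u\in A^{K^n}$ {\em traces} $x$ on $K^j$ if $d(h.x,u(h))\leq\varepsilon$ for all $h\in K^j$.
Suppose that this holds for some $1\leq j\leq n$, and let $h\in K^{j-1}$. Since $Kh\subseteq K^j$, we can apply
(\ref{rule}) to the point $h.x$ and to $p=(u(kh))_{k\in K}$. As $\rho(s)$ commutes with $h$, we get
$d(h.\rho(s)x,F_s(u)(h))\leq\varepsilon$. Thus $F_s(u)$ traces $\rho(s)x$ on $K^{j-1}$. By induction, if $u$
traces $x$ on $K^n$ and $w$ is a word of length at most $n$ which represents $\omega\in Q$, then
\begin{equation}\label{output}
d(\rho(\omega)x,F_w(u)(e))\leq\varepsilon.
\end{equation}

\medskip

{\it \underline{Step 3:} the initial state.} Since $\rho(z)\neq\id$, some point is moved by $\rho(z)$. By
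expansiveness, and because $\rho(z)$ commutes with the action, a point $x$ of its orbit satisfies
$d(\rho(z)x,x)>2\varepsilon$. We take an initial state $u$ which traces $x$ on $K^n$, and we set
$A_1=\{y\in A:d(y,x)>\varepsilon\}$.

Let $w$ be a word of length at most $n$. If $w$ represents $e$, then (\ref{output}) gives $F_w(u)(e)\notin A_1$.
If $w$ represents $z$, then $F_w(u)(e)$ is at distance at most $\varepsilon$ from $\rho(z)x$, so it belongs to
$A_1$.
\end{proof}

\section{The group associated to a Toeplitz array}

In this section $x$ is an array adapted to a scheme $(\Gamma_k,v_k)_{k\geq0}$. We regard its values as elements
of $\F_2$.

Let $C$ be the vector space over $\F_2$ with basis $(z_k)_{k\geq1}$. We define $\xi:G\to C$ by
$$\xi(g)=x(g)z_k\quad\mbox{for }g\in J_k.$$
Let $V$ be the space of finitely supported functions from $G$ to $\F_2$, and let $\delta_g\in V$ be the
indicator function of $g$. The group $G$ acts linearly on $V$ by $g\cdot\delta_h=\delta_{gh}$. The bilinear map
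$\beta:V\times V\to C$ given by
$$\beta(\delta_g,\delta_h)=\xi(g^{-1}h)$$
is invariant under this action. We write $c_k$, $\xi_k$ and $\beta_k$ for the coordinates on $z_k$ of a vector
$c\in C$, of $\xi$ and of $\beta$. Since $\beta$ is bilinear, the set $U=V\times V\times C$ is a group for the
product
$$(f,f',c)(\tilde f,\tilde f',\tilde c)=\big(f+\tilde f,\ f'+\tilde f',\ c+\tilde c+\beta(f,\tilde f')\big).$$
Since $\beta$ is invariant, $G$ acts on $U$ by the automorphisms $g\cdot(f,f',c)=(g\cdot f,g\cdot f',c)$.

\begin{definition}
The {\em group associated to $x$} (and to the scheme) is the semidirect product $W(x)=U\rtimes G$.
\end{definition}

We write its elements as $(f,f',c)g$, and we identify $C$ with the central subgroup $\{(0,0,c):c\in C\}$. The
quotient $W(x)/C$ is the wreath product $\F_2^2\wr G$. In particular, $W(x)$ is solvable whenever $G$ is, and its
derived length exceeds that of $G$ by at most $2$. We set
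$$a=(\delta_e,0,0),\qquad b=(0,\delta_e,0),\qquad S=T\cup\{a,b\}.$$

\begin{lemma}\label{commutator}
We have $a^2=b^2=e$, and
$$(a\,g\,b\,g^{-1})^2=\xi(g)\quad\mbox{for every }g\in G.$$
The set $S$ is a finite symmetric generating set of $W(x)$.
\end{lemma}

\begin{proof}
The first equalities are clear. Since $gbg^{-1}=(0,\delta_g,0)$, we have $agbg^{-1}=(\delta_e,\delta_g,\xi(g))$.
The square of this element is $(0,0,2\xi(g)+\beta(\delta_e,\delta_g))=(0,0,\xi(g))$. As $x$ takes the value $1$
in every stage, the group generated by $S$ contains every $z_k$. It also contains $G$ and all the elements
$(\delta_g,0,0)$ and $(0,\delta_g,0)$, so it is $W(x)$.
\end{proof}

The periodicity of the stages gives the following property.

\begin{proposition}\label{RF}
The group $W(x)$ is residually finite.
\end{proposition}

\begin{proof}
Let $m\geq1$. For $k\leq m$, the function $\xi_k$ is the indicator of a union of cosets of $\Gamma_k$, hence of
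$\Gamma_m$. So $(\xi_1,\ldots,\xi_m)$ induces a map $G/\Gamma_m\to\F_2^m$. We repeat the above construction with
the finite group $G/\Gamma_m$ in place of $G$, with $\F_2^m$ in place of $C$, and with this map in place of
$\xi$. We obtain a finite group $W_m$.

Let $\sigma$ be the linear map which sends $\delta_g$ to $\delta_{g\Gamma_m}$. It is equivariant, and the
bilinear map of $W_m$ takes the value $(\beta_1(f,f'),\ldots,\beta_m(f,f'))$ at $(\sigma f,\sigma f')$, as one
checks on the basis. Therefore
$$(f,f',c)g\longmapsto\big(\sigma f,\sigma f',(c_1,\ldots,c_m)\big)\,g\Gamma_m$$
is a homomorphism from $W(x)$ to $W_m$.

Let $(f,f',c)g\neq e$. For $m$ large enough, $c_k=0$ for all $k>m$, and the projection $G\to G/\Gamma_m$ is
injective on the union of $\{e,g\}$ and the supports of $f$ and $f'$. The image of this element in $W_m$ is then
nontrivial.
\end{proof}

\begin{proposition}\label{embeds}
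The group $W(x)$ embeds in the automorphism group of a $G$-subshift.
\end{proposition}

\begin{proof}
We apply Lemma \ref{realization} to the set $Y=W(x)\times\{1,2,\ldots\}$, on which $W(x)$ acts by right
multiplication on the first factor. The alphabet is $\Sigma=\F_2^6$, and we write $u=(u_1,\ldots,u_6)$ for an
element of $\Sigma^G$. For $\omega=(f,f',c)g$ and $k\geq1$, we define
$$\theta(\omega,k)(h)=\big(f(gh),\ f'(gh),\ \beta_k(f,\delta_{gh}),\ c_k\delta_e(h),\ \xi_k(h),\
\delta_e(h)\big).$$
The right multiplications by the generators are
\begin{align*}
\omega a&=(f+\delta_g,\,f',\,c)\,g,\\
\omega b&=(f,\,f'+\delta_g,\,c+\beta(f,\delta_g))\,g,\\
\omega t&=(f,\,f',\,c)\,gt\qquad\mbox{for }t\in T.
\end{align*}
Observe that $\delta_g(gh)=\delta_e(h)$ and $\beta_k(\delta_g,\delta_{gh})=\xi_k(h)$. So condition (1) of the
lemma holds for the block maps
\begin{align*}
\phi_a(u)&=(u_1+u_6,\ u_2,\ u_3+u_5,\ u_4,\ u_5,\ u_6),\\
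\phi_b(u)&=(u_1,\ u_2+u_6,\ u_3,\ u_4+u_3u_6,\ u_5,\ u_6),\\
\phi_t(u)(h)&=\big(u_1(th),\ u_2(th),\ u_3(th),\ u_4(h),\ u_5(h),\ u_6(h)\big),
\end{align*}
where sums and products are pointwise.

Suppose that $\omega=(f,f',c)g$ satisfies $\theta(y\omega)=\theta(y)$ for all $y\in Y$. Taking $y=(e,k)$ for
every $k$, we get $f=f'=0$ and $c=0$. Taking then $y=(a,1)$ and comparing the first coordinates, we get
$\delta_e(gh)=\delta_e(h)$ for all $h$, so $g=e$. This is condition (2).
\end{proof}

\section{Groups excluded from the automorphisms of expansive systems}

We now choose the array. We fix an order on $T$, and for $g\in G$ we let $\bar g$ be the first word on $T$, in
the lexicographic order, among the shortest ones that represent $g$. We regard $S=T\cup\{a,b\}$ as an abstract
set of letters, and we consider the word
$$w_g=(a\,\bar g\,b\,\bar g^{-1})^2.$$
It does not depend on any array. If $g\in B_n$ and $n\geq1$, its length is at most $8n$.

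\begin{proposition}\label{hard}
There exist a scheme $(\Gamma_k,v_k)_{k\geq0}$, a Toeplitz array $x$ adapted to it, and integers
$0=n_0<n_1<n_2<\cdots$ with the following property. For $k\geq1$, let
$$N_k=\lfloor\gamma(n_k)^{1-1/k}\rfloor\qquad\mbox{and}\qquad E_k=J_k\cap B_{n_k}.$$
Then no $(k+1,N_k)$-network over $S$ satisfies
$$\{g\in E_k:\ w_g\mbox{ is accepted}\}=\{g\in E_k:\ x(g)=1\}.$$
Moreover, if $G$ is finitely presented, then $x$ can be taken computable.
\end{proposition}

\begin{proof}
We start from $\Gamma_0=G$, $v_0=e$ and $n_0=0$. Let $k\geq1$, and suppose that $\Gamma_{k-1}$, $v_{k-1}$ and
$n_{k-1}$ are defined.

\medskip

{\it \underline{Step 1:} choice of $n_k$.} Let $R$ be such that $B_R$ meets every coset of the normal subgroup
$\Gamma_{k-1}$, and let $n>R$. For each $g\in B_{n-R}$ there is $g'\in B_R$ with
$g'g\in v_{k-1}\Gamma_{k-1}\cap B_n$. Together with $\gamma(n)\leq\gamma(R)\gamma(n-R)$, this gives
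$$|v_{k-1}\Gamma_{k-1}\cap B_n|\geq\frac{\gamma(n-R)}{\gamma(R)}\geq\frac{\gamma(n)}{\gamma(R)^2}.$$
On the other hand, $\gamma(n)$ tends to infinity, so Lemma \ref{count} yields
$$\log_2M\big(k+1,\lfloor\gamma(n)^{1-1/k}\rfloor\big)=o(\gamma(n))\quad\mbox{as }n\to\infty.$$
Thus we can choose $n_k>n_{k-1}$ such that the set $E=v_{k-1}\Gamma_{k-1}\cap B_{n_k}$ satisfies
\begin{equation}\label{many}
M(k+1,N_k)<2^{|E|}.
\end{equation}

\medskip

{\it \underline{Step 2:} choice of $v_k$ and $\Gamma_k$.} The coset $v_{k-1}\Gamma_{k-1}$ is infinite, so it
contains an element $v_k$ outside $B_{n_k}$. By residual finiteness, there is a normal subgroup
$\Gamma_k\subseteq\Gamma_{k-1}$ of finite index in $G$ such that the projection $G\to G/\Gamma_k$ is injective on
$B_{n_k}\cup\{v_k\}$. Then
\begin{equation}\label{separate}
\Gamma_k\cap B_{n_k}=\{e\}\qquad\mbox{and}\qquad v_k\Gamma_k\cap B_{n_k}=\emptyset.
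\end{equation}
In particular $E_k=E$, and the elements of $E_k$ lie in distinct cosets of $\Gamma_k$, all contained in $J_k$.

\medskip

{\it \underline{Step 3:} filling of $J_k$.} Each $(k+1,N_k)$-network determines a subset of $E_k$, formed by the
$g$ for which it accepts $w_g$. By (\ref{many}), some subset $P_k\subseteq E_k$ is determined by none of them. It
is not empty, because a network may reject every word. We set $x=1$ on $P_k\Gamma_k$ and $x=0$ on the rest of
$J_k$. By Step 2, we have $\{g\in E_k:x(g)=1\}=P_k$.

\medskip

By (\ref{separate}), the sequence $(\Gamma_k,v_k)_{k\geq0}$ is a scheme. The array $x$ is adapted to it and has
the required property.

Finally, suppose that $G$ is finitely presented. Being residually finite, it has a solvable word problem, and we
can enumerate its homomorphisms to finite groups. So $n_k$, $v_k$, $\Gamma_k$ and $P_k$ can be found by
exhaustive searches. By (\ref{separate}), the ball $B_{n_k}$ is contained in $J_1\cup\cdots\cup J_k$, so the
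first $k$ stages determine $x$ on it. Hence $x$ is computable.
\end{proof}

\begin{theorem}\label{main}
Let $G$ be an infinite, finitely generated, residually finite group, and let $x$ be a $G$-Toeplitz array given
by Proposition \ref{hard}. The finitely generated group $W(x)$ is residually finite and it embeds in the
automorphism group of a $G$-subshift.

If $H$ grows more slowly than $G$ and $(X,H)$ is an expansive system, then every homomorphism
$\rho:W(x)\to\Aut(X,H)$ satisfies $\rho(z_k)=\id$ for all large $k$. In particular, $W(x)$ does not embed in
$\Aut(X,H)$.
\end{theorem}

\begin{proof}
The first assertions are Lemma \ref{commutator} and Propositions \ref{RF} and \ref{embeds}.

Let $q$ and $K$ be given by Proposition \ref{simulation} for $\rho$ and the generating set $S$. Applying the
growth hypothesis to the finite set $K^8$, we get $\alpha<1$ such that $|K^{8n}|\leq\gamma(n)^\alpha$ for all
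large $n$. So, for every large enough $k$,
\begin{equation}\label{size}
q\leq k+1\qquad\mbox{and}\qquad|K^{8n_k}|\leq N_k.
\end{equation}
Fix such a $k$, and suppose that $\rho(z_k)\neq\id$. By Proposition \ref{simulation} and (\ref{size}), there is a
$(k+1,N_k)$-network which, among the words of length at most $8n_k$, accepts those that represent $z_k$ and
rejects those that represent $e$.

Let $g\in E_k$. The word $w_g$ has length at most $8n_k$. By Lemma \ref{commutator}, it represents $z_k$ if
$x(g)=1$, and $e$ if $x(g)=0$. So the network accepts $w_g$ if and only if $x(g)=1$. This contradicts
Proposition \ref{hard}.
\end{proof}

The corollaries below follow by varying $G$. The first one answers the question of the introduction, and it
shows that the class of subgroups which occur depends on the dimension.

\begin{corollary}\label{dimension}
For every $d\geq1$ there is a finitely generated, residually finite, solvable group of derived length at most
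$3$ which embeds in the automorphism group of a $\Z^{d+1}$-subshift, but in that of no $\Z^d$-subshift.
\end{corollary}

\begin{proof}
Take $G=\Z^{d+1}$ and $H=\Z^d$ in Theorem \ref{main}.
\end{proof}

\begin{corollary}\label{all}
There is a finitely generated, residually finite, solvable group which embeds in $\Aut(X,H)$ for no expansive
system $(X,H)$ with $H$ of subexponential growth.
\end{corollary}

\begin{proof}
Take for $G$ the Baumslag--Solitar group $BS(1,2)=\Z[1/2]\rtimes\Z$. It is finitely presented, residually finite
and metabelian, and it has exponential growth.
\end{proof}

\begin{corollary}\label{trivial}
There exist
\begin{enumerate}
\item an infinite, finitely generated, simple, amenable group $L$,
\item an infinite, finitely presented group $P$,
\end{enumerate}
such that every homomorphism from $L$ or from $P$ to $\Aut(X,H)$ is trivial, for every expansive system $(X,H)$
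with $H$ of subexponential growth.
\end{corollary}

\begin{proof}
Let $G=BS(1,2)$, and let $x$ be a computable array given by Proposition \ref{hard}.

(1) Kionke and Schesler prove in \cite{KS} that every finitely generated, residually finite, amenable group
embeds in a finitely generated, simple, amenable group. Let $L$ be such a group containing the solvable group
$W(x)$. By Theorem \ref{main}, a homomorphism from $L$ to $\Aut(X,H)$ has a nontrivial kernel, so it is trivial.

(2) Let $\overline W$ be the quotient of $W(x)$ by the subspace of $C$ spanned by the vectors $z_k+z_{k+1}$. This
subspace is central and has index $2$ in $C$. So all the $z_k$ have the same image $z$ in $\overline W$, and
$z\neq e$. By Theorem \ref{main}, every homomorphism from $\overline W$ to $\Aut(X,H)$ sends $z$ to the identity.

The group $\overline W$ is given by the formulas of Section 4, with $\F_2$ in place of $C$ and $x$ in place of
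$\xi$. Since $x$ is computable and $G$ has a solvable word problem, $\overline W$ has a solvable word problem. By
Higman's theorem \cite{Hi}, it embeds in a finitely presented group $P_0$. Now, for any finitely presented group
$P_0$ and any $z\neq e$ in $P_0$, there is a finitely presented group $P$ containing $P_0$ in which the normal
closure of $z$ is the whole group \cite[Lemma 3.6]{Mi}. A homomorphism from $P$ to $\Aut(X,H)$ sends $z$ to the
identity, so it is trivial.
\end{proof}

\section{Subshifts over groups which are not supramenable}

A group $H$ is {\em supramenable} if each nonempty subset of $H$ has measure $1$ for some finitely additive
invariant measure on $H$ with values in $[0,\infty]$. A group of subexponential growth is supramenable, while a
non-amenable group, or a group which contains a free subsemigroup on two generators, is not \cite{Ro}.

Let $F$ be the free group of rank two, and let $S$ now denote the set formed by its two generators and their
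inverses. We use the following result of Kellerhals, Monod and R{\o}rdam \cite{KMR}: a countable group $H$ is not
supramenable if and only if there are an injective map $\iota:F\to H$ and a finite set $K\subseteq H$ such that
$$\iota(sv)\iota(v)^{-1}\in K\quad\mbox{for all }s\in S\mbox{ and }v\in F.$$

\begin{proposition}\label{universal}
If the countable group $H$ is not supramenable, then every countable group embeds in the automorphism group of
an $H$-subshift.
\end{proposition}

\begin{proof}
Every countable group embeds in a group with two generators \cite{HNN}. So it is enough to treat a group $Q$
with a surjective homomorphism $\pi:F\to Q$. It acts faithfully on the right on $Y=\{0,1\}^Q$ by
$(y\omega)(\omega')=y(\omega\omega')$.

Let $\Sigma=(\{0,1\}\times K^S)\cup\{*\}$. For $y\in Y$ we define $\theta(y)\in\Sigma^H$ by
$$\theta(y)(\iota(v))=\Big(y(\pi(v)),\ \big(\iota(sv)\iota(v)^{-1}\big)_{s\in S}\Big)\quad\mbox{for }v\in F,$$
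and $\theta(y)(h)=*$ for $h\notin\iota(F)$. The map $\theta$ is injective, so condition (2) of Lemma
\ref{realization} holds.

For $s\in S$ we define a block map $\phi_s$. If $u(h)=(i,(k_r)_{r\in S})$ and $u(k_sh)$ is a symbol different
from $*$, with first coordinate $j$, we put $\phi_s(u)(h)=(j,(k_r)_{r\in S})$. In the other cases we put
$\phi_s(u)(h)=u(h)$. For $u=\theta(y)$ and $h=\iota(v)$ we have $k_sh=\iota(sv)$, so $j=y(\pi(s)\pi(v))$. Hence
$\phi_s(\theta(y))=\theta(y\pi(s))$, which is condition (1).
\end{proof}

\begin{theorem}
Let $H$ be a finitely generated group which is linear or elementary amenable. Every countable group embeds in
the automorphism group of some $H$-subshift if and only if $H$ is not virtually nilpotent.
\end{theorem}

\begin{proof}
If $H$ is virtually nilpotent, it has polynomial growth, and Corollary \ref{all} gives a group which does not
embed. Otherwise, $H$ contains a free subsemigroup on two generators. This is a theorem of Chou \cite{Ch} when
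$H$ is elementary amenable. When $H$ is linear, it is either virtually solvable, hence elementary amenable, or it
contains a non-abelian free group \cite{Ti}. So $H$ is not supramenable, and Proposition \ref{universal} applies.
\end{proof}

\begin{remark}
{\rm Among all the countable groups $H$, Corollary \ref{all} and Proposition \ref{universal} leave undecided only
the supramenable ones that have a finitely generated subgroup of exponential growth. We know of no such group,
and their existence is a question of Rosenblatt (see \cite{KMR}). Note also that our obstruction relies on the
complexity of the relations. It does not decide whether $BS(1,n)$ or $SL(3,\Z)$, which are excluded in zero
entropy by \cite{CFKP}, embed in the automorphism group of a $\Z$-subshift of positive entropy.}
\end{remark}

\end{document}
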